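\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\area}{\mathcal{A}}
\newcommand{\cuts}{\mathcal{D}}
\DeclareMathOperator{\Ric}{Ric}
\keywords{Mean curvature flow, Ancient solutions, Unknottedness, Thurston norm}
\subjclass[2020]{53E10, 53A10, 57K30}
\title[Ancient solutions are unknotted]{Closed Ancient Solutions to Mean Curvature Flow in $\sphere^3$ and $\RR^3$ are Unknotted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed, connected, embedded ancient solution to the mean curvature flow in $\sphere^3$ or $\RR^3$ is unknotted. No convexity is assumed, and no bound on area, entropy or curvature. In $\sphere^3$ this classifies ancient solutions up to isotopy: there is exactly one class in each genus. The main step is a sharp inequality, valid for every closed embedded flow, which bounds the area of a surface spanning the complement from below by its Thurston norm times the elapsed time. For an ancient solution the Thurston norm must therefore vanish on every finite cover of the complement, and we determine what this means topologically. The same argument describes the complement of an ancient solution in any closed oriented three-manifold of non-negative scalar curvature.
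\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $N$ be an oriented Riemannian three-manifold. We consider smooth, closed, embedded surfaces $M_t = F_t(M) \subset N$ moving by their mean curvature vector,
\begin{equation}
\label{eq:mcf}
\frac{\partial F_t}{\partial t} = \vec{H}.
\end{equation}
A solution is \emph{ancient} if it is defined, smooth and embedded on an interval $(-\infty,T)$. A closed connected surface in $\sphere^3$ is \emph{unknotted} if it bounds a handlebody on each side. By Waldhausen's theorem \cite{Wal68}, it is then isotopic to the standard surface of its genus. For surfaces in $\RR^3$ we use the same definition in $\RR^3 \cup \{\infty\}$. Our main result is the following.

\begin{theorem}[Topological Classification of Ancient Solutions]
\label{thm:main}
Let $N$ be Euclidean $\RR^3$, or $\sphere^3$ with any metric of non-negative scalar curvature. Then every closed, connected, embedded ancient solution to the mean curvature flow in $N$ is unknotted. In the round $\sphere^3$, a closed connected surface is isotopic to a time slice of an ancient solution if and only if it is unknotted.
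\end{theorem}

Bryan and Louie \cite{BL16} showed that a convex ancient solution on $\sphere^2$ is an equator or a shrinking circle. For convex or pinched hypersurfaces of higher dimensional spheres see \cite{HS15,BIS16}. Choi and Mantoulidis \cite{CM22} replaced convexity by a length bound on $\sphere^2$, and classified the ancient solutions in $\sphere^3$ whose area stays below $2\pi^2+\delta$. In Euclidean space, the asymptotically cylindrical solutions are classified by Bamler and Lai \cite{BaL25}, completing a long line of work, and the embedded plane curves of finite entropy are classified in \cite{CSSZ26}. All these results assume something that controls the flow as $t \to -\infty$. Outside their scope there are many examples \cite{BLM21}, and even a closed embedded ancient curve may have unbounded entropy \cite{Cha22,ZOKA22}. It is natural to ask whether being ancient, by itself, restricts a surface.

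For stationary and self-similar solutions the conclusion of Theorem \ref{thm:main} is known. Lawson \cite{Law70b} proved that closed embedded minimal surfaces in the round $\sphere^3$ are unknotted, and Meeks, Simon and Yau \cite{MSY82} extended this to non-negative scalar curvature. Mramor and Wang \cite{MW20} proved it for closed self-shrinkers in $\RR^3$; see \cite{Mra20} for non-compact shrinkers. These results do not pass to general ancient solutions by taking a backwards limit. Without an area or entropy bound there may be no limit, and a limit with multiplicity does not remember the isotopy class. To our knowledge, Theorem \ref{thm:main} is the first restriction on the isotopy class that holds for all closed embedded ancient solutions.

Our proof takes no limit of the flow. It starts from a step in \cite{BL16}, where the Gauss-Bonnet theorem gives the equation $A' = A - 2\pi$ for the area enclosed by a curve on $\sphere^2$. We show that one dimension higher, this equation survives as an inequality for least area surfaces with free boundary on $M_t$. For example, suppose that $M_t$, $t \geq 0$, is a torus in $\RR^3$ around a knot of genus $\gamma \geq 1$. Then every Seifert surface $S$ with boundary on $M_t$ satisfies
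\[
\operatorname{Area}(S) \geq 2\pi(2\gamma-1)\,t.
\]
Like a Harnack inequality, this holds whatever the initial data, and it improves with the age of the solution. It prevents a knotted torus from being infinitely old.

Combining stability with the Gauss equation and Gauss-Bonnet is due to Schoen and Yau \cite{SY79}, and the free boundary version of the calculation appears in work of Ambrozio \cite{Amb15}. For a fixed metric, relations between scalar curvature and the Thurston norm were found by Kronheimer and Mrowka \cite{KM97} and, with boundary, by Bray and Stern \cite{BS23}. The idea of following the area of a minimal surface along a flow comes from the Ricci flow \cite{Ham99,Per03,CoM05}. The observation added here is that the boundary mean curvature term in the stability inequality, which has no sign, is exactly the rate of change of area under \eqref{eq:mcf}.

Section \ref{sec:prelim} fixes notation and states the results we quote. In section \ref{sec:area} we prove the area inequality, Theorem \ref{thm:area}, and show that it is sharp. As a by-product, a knotted torus in $\sphere^3$ becomes singular within a time logarithmic in its area. In higher genus the Thurston norm of the complement may fail to detect knotting, so in section \ref{sec:covers} we show that a finite cover always does. Section \ref{sec:unknotted} puts these together. There we describe the complement of an ancient solution in any closed $N$ of non-negative scalar curvature (Theorem \ref{thm:regions}), and prove a quantitative form of Theorem \ref{thm:main} (Theorem \ref{thm:lifespan}).

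\section{Notation and Preliminaries}
\label{sec:prelim}

Throughout, $X$ is a compact, connected, oriented three-manifold with boundary. A \emph{surface in $X$} is a compact, oriented, properly embedded surface, possibly disconnected and possibly closed. It has a class $[S] \in H_2(X,\partial X)$, where coefficients are in $\ZZ$ unless stated otherwise. The algebraic intersection number of a loop $c$ with $S$ is written $c \cdot S$.

\subsection{Moving regions}
\label{sec:regions}

Let $J$ be an interval and let $\Phi : X \times J \to N$ be a smooth map such that each $\Phi_t$ is an immersion. Let $g_t$ be the metric on $X$ pulled back by $\Phi_t$, and write $|S|_t$ for the $g_t$-area of $S$. Along $\partial X$, let $\nu$ be the outward unit normal and set
\[
B(v,w) = \langle \nabla_v \nu, w\rangle, \qquad H = \operatorname{tr} B, \qquad V = \langle \partial_t \Phi, d\Phi_t(\nu) \rangle.
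\]
Thus $H>0$ for a Euclidean ball, and the boundary moves by \eqref{eq:mcf} exactly when $V = -H$. We call $\Phi$ a \emph{supersolution} if
\begin{equation}
\label{eq:super}
V + H \geq 0 \quad \text{on } \partial X \times J.
\end{equation}

Let $M_t$ be a closed embedded solution of \eqref{eq:mcf} on a compact time interval. By isotopy extension, each compact component of $N$ cut open along $M_t$ is a supersolution, with equality in \eqref{eq:super}. If $N = \RR^3$ and $M_t$ stays inside a fixed round ball, then the part of the unbounded component lying in that ball is also a supersolution, since $V=0$ and $H>0$ on the fixed sphere. Finally, composing a supersolution with a finite covering $X' \to X$ gives another supersolution.

\subsection{The Thurston norm}
\label{sec:norm}

For a surface $S$ with components $S_i$, let $\chi_-(S) = \sum_i \max\{0,-\chi(S_i)\}$. The \emph{Thurston norm} of $\alpha \in H_2(X,\partial X)$ is the non-negative integer
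\[
x(\alpha) = \min\{\chi_-(S) : [S] = \alpha\}.
\]
It satisfies $x(\alpha+\beta) \leq x(\alpha)+x(\beta)$ and $x(k\alpha) = |k|x(\alpha)$ \cite{Thu86}. If $X$ is the exterior of a knot of genus $\gamma \geq 1$, then $H_2(X,\partial X) \cong \ZZ$ and a generator has norm $2\gamma-1$.

Removing an open ball from the interior of $X$ changes neither $H_2(X,\partial X) \cong H^1(X)$ nor $x$. Indeed, a surface can be moved off the ball, and a surface with boundary curves on the new sphere can be capped off with disjoint discs without increasing $\chi_-$.

\subsection{Least area surfaces}

For $\alpha \in H_2(X,\partial X)$, let $\area_t(\alpha)$ be the infimum of the $g_t$-mass of the integral currents with boundary in $\partial X$ that represent $\alpha$. We use the standard existence and regularity theory for this problem: see \cite{FF60,Fed69} for existence and interior regularity, and \cite{Gru87} for regularity at the free boundary.

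\begin{prop}
\label{prop:gmt}
Let $\alpha \neq 0$. There are finitely many smooth connected surfaces $S_i$ in $X$, meeting $\partial X$ orthogonally along $\partial S_i$, and positive integers $m_i$, such that
\[
\alpha = \sum_i m_i [S_i], \qquad \area_t(\alpha) = \sum_i m_i |S_i|_t.
\]
\end{prop}

No convexity of $\partial X$ is needed here, because any part of a competitor lying in $\partial X$ may be discarded. Each $S_i$ has least area in its own class, as otherwise replacing it would lower the total. So each $S_i$ is a two-sided, stable, free boundary minimal surface.

\subsection{Three-manifold topology}
\label{sec:topology}

For the classical facts in this paragraph see \cite{Hem76}. There is a finite disjoint collection $\cuts$ of spheres and properly embedded discs in $X$ with the following property. If we cut $X$ along $\cuts$ and fill all boundary spheres with balls, then each component is irreducible and has incompressible, possibly empty, boundary. We fix any such $\cuts$ and call these filled components the \emph{pieces} of $X$. If $X$ is irreducible, $\cuts$ may be chosen to consist of discs. The group $\pi_1(X)$ is the free product of a free group and the fundamental groups of the pieces. A piece $Y$ with non-empty boundary is aspherical, $\pi_1(Y)$ is infinite and torsion free, and each component of $\partial Y$ is $\pi_1$-injective. These properties pass to finite covers.

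Let $P$ be an annulus or a torus. A map $(P,\partial P) \to (Y,\partial Y)$ is \emph{essential} if it is $\pi_1$-injective and is not homotopic, as a map of pairs, into $\partial Y$. We need two deeper results. The first is the enclosing property of the characteristic submanifold.

\begin{theorem}[Jaco-Shalen \cite{JS79}, Johannson \cite{Joh79}]
\label{thm:jsj}
A piece $Y$ with non-empty boundary contains a compact, possibly empty, three-dimensional submanifold $W$ such that:
\begin{enumerate}
\item each component of $W$ is either Seifert fibred, or an $I$-bundle over a compact surface meeting $\partial Y$ in the associated $\partial I$-bundle;
\item the frontier of $W$ in $Y$ consists of incompressible annuli and tori;
\item every essential map of an annulus or torus into $Y$ is homotopic, as a map of pairs, into $W$.
\end{enumerate}
\end{theorem}

The second is that $\pi_1(Y)$ is virtually residually finite rationally solvable.

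\begin{theorem}[Agol, Liu, Przytycki, Wise]
\label{thm:rfrs}
If $Y$ is a piece with non-empty boundary, then $\pi_1(Y)$ has finite index subgroups $G_0 \supset G_1 \supset \cdots$ with trivial intersection, such that each $G_{i+1}$ contains the kernel of $G_i \to H_1(G_i;\QQ)$.
\end{theorem}

Indeed, the fundamental group of a compact aspherical three-manifold with non-empty boundary has a finite index subgroup that embeds in a right-angled Artin group \cite{Wis21,Ago13,Liu13,PW14,PW18}. Such groups have the stated property by \cite{Ago08}. The book \cite{AFW15} gives an account of both steps. Theorems \ref{thm:jsj} and \ref{thm:rfrs} are not needed for Theorem \ref{thm:main} when $M$ is a torus.

\section{Area Inequality and Knotted Tori}
\label{sec:area}

In this section the scalar curvature of $N$ satisfies $R \geq \kappa$ for a constant $\kappa \in \RR$. We first compute how the area of a stable surface responds to the motion of the boundary.

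\begin{lemma}
\label{lem:variation}
Let $\Phi$ be a supersolution. Let $S$ be a connected surface in $X$ that is a stable free boundary minimal surface for $g_t$. Then
\[
\frac{d}{ds}\Big|_{s=t} |S|_s \geq -2\pi\chi(S) + \frac{\kappa}{2}|S|_t.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the vector field on $X$ with $d\Phi_t(Z) = \partial_t\Phi$. Then $\partial_t g_t$ is the Lie derivative of $g_t$ along $Z$. Since $S$ is minimal and its outward conormal is $\nu$, the divergence theorem and \eqref{eq:super} give
\begin{equation}
\label{eq:first}
\frac{d}{ds}\Big|_{s=t} |S|_s = \int_S \operatorname{div}_S Z = \int_{\partial S} V \geq -\int_{\partial S} H.
\end{equation}

Let $n$ be the unit normal of $S$, let $A$ be its second fundamental form and $K$ its Gauss curvature. Let $\tau$ be the unit tangent of $\partial S$. By orthogonality, $\{\tau,n\}$ is an orthonormal basis of the tangent plane of $\partial X$ along $\partial S$. Moreover $B(\tau,\tau)$ is the geodesic curvature $k$ of $\partial S$ in $S$. Hence
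\begin{equation}
\label{eq:split}
H = k + B(n,n) \quad \text{along } \partial S.
\end{equation}

Stability means that
\[
\int_S |\nabla f|^2 - \big(\Ric(n,n)+|A|^2\big)f^2 - \int_{\partial S} B(n,n) f^2 \geq 0
\]
for all smooth $f$. The Gauss equation gives $\Ric(n,n)+|A|^2 = \frac12(R+|A|^2) - K$. Taking $f=1$, we obtain
\[
-\int_{\partial S} B(n,n) \geq \frac{\kappa}{2}|S|_t - \int_S K.
\]
With \eqref{eq:split} and Gauss-Bonnet, this yields
\[
-\int_{\partial S} H \geq \frac{\kappa}{2}|S|_t - \int_S K - \int_{\partial S} k = \frac{\kappa}{2}|S|_t - 2\pi\chi(S).
\]
Now apply \eqref{eq:first}. The argument is the same if $\partial S$ is empty.
\end{proof}

A minimiser in a given class may have many disc components, and for these the topological term has the wrong sign. We avoid them by minimising the ratio of area to Thurston norm over all classes at once.

\begin{theorem}[Area Inequality]
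\label{thm:area}
Let $\Phi : X \times [0,T] \to N$ be a supersolution, where $R \geq \kappa$ on $N$. Then for every $\alpha \in H_2(X,\partial X)$ and every $t \in [0,T]$,
\[
\area_t(\alpha) \geq 2\pi\, x(\alpha) \int_0^t e^{\kappa s/2}\,ds.
\]
In particular, if $R \geq 0$, every surface $S$ in $X$ satisfies $|S|_t \geq 2\pi t\, x([S])$.
\end{theorem}

\begin{proof}
We may assume that $x$ is not identically zero. Define
\[
\mu(t) = \inf\left\{ \frac{\area_t(\alpha)}{x(\alpha)} : x(\alpha) > 0 \right\} \in [0,\infty).
\]
The metrics $g_t$ are smooth on the compact set $X \times [0,T]$. So there is a constant $C$ such that, on every tangent two-plane, the first and second time derivatives of the area element are bounded in absolute value by $C$ times the area element. It follows that $\mu(t) \leq e^{C|t-s|}\mu(s)$, and so $\mu$ is Lipschitz. After enlarging $C$, it also follows that
\begin{equation}
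\label{eq:taylor}
|S|_{t-h} \leq |S|_t - h\,\frac{d}{ds}\Big|_{s=t}|S|_s + Ch^2|S|_t
\end{equation}
for every surface $S$ and $0 < h \leq t$.

Fix $t \in (0,T]$ and $\epsilon>0$. Choose $\alpha$ with $x(\alpha)>0$ and $\area_t(\alpha) \leq (\mu(t)+\epsilon)x(\alpha)$. Let $S_i$ and $m_i$ be given by Proposition \ref{prop:gmt}. Since $x$ is subadditive,
\[
\sum_i m_i|S_i|_t \leq (\mu(t)+\epsilon)\sum_i m_i\, x([S_i]).
\]
Hence one of the components, call it $S$, satisfies
\begin{equation}
\label{eq:component}
|S|_t \leq (\mu(t)+\epsilon)\,x([S]).
\end{equation}
In particular $x([S])>0$. As $S$ is connected, the definition of the norm then gives $-\chi(S) \geq x([S])$.

By Lemma \ref{lem:variation} and \eqref{eq:taylor},
\[
|S|_{t-h} \leq \Big(1 - \frac{\kappa h}{2} + Ch^2\Big)|S|_t - 2\pi h\,x([S]).
\]
Take $h$ so small that the bracket is positive. Dividing by $x([S])$ and using \eqref{eq:component}, we find
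\[
\mu(t-h) \leq \Big(1 - \frac{\kappa h}{2} + Ch^2\Big)(\mu(t)+\epsilon) - 2\pi h.
\]
The constant $C$ does not depend on $S$, so we may let $\epsilon \to 0$ and then $h \to 0$. Thus
\[
\mu' \geq 2\pi + \frac{\kappa}{2}\mu
\]
wherever $\mu$ is differentiable. Since $\mu$ is Lipschitz and $\mu(0) \geq 0$, integration completes the proof.
\end{proof}

\begin{remark}
The inequality is sharp. Let $\Sigma$ be a closed oriented surface of constant curvature $\kappa/2$, and let $N = \Sigma \times \sphere^1$. Let $D_t \subset \Sigma$ be a connected region with $\chi(D_t)<0$ whose boundary moves by curve shortening, and consider $D_t \times \sphere^1$. The class of a slice has norm $-\chi(D_t)$, and its least area is $a(t) = \operatorname{Area}(D_t)$. By Gauss-Bonnet,
\[
a' = -2\pi\chi(D_t) + \frac{\kappa}{2}a.
\]
Taking for $D_0$ thin neighbourhoods of a fixed graph makes $a(0)$ arbitrarily small, while the flows exist for a uniform time.
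\end{remark}

\begin{cor}
\label{cor:vanishing}
Let $N$ be closed with $R \geq 0$, and let $M_t$ be a closed embedded ancient solution. Let $X$ be a component of $N$ cut open along $M_{t_0}$. Then the Thurston norm vanishes identically on every finite cover of $X$.
\end{cor}

\begin{proof}
Let $S$ be a surface in a finite cover. For any $T>0$, Theorem \ref{thm:area} on the interval $[t_0-T,t_0]$ gives $2\pi T\,x([S]) \leq |S|_{t_0}$. Let $T \to \infty$.
\end{proof}

The inequality also says something forwards in time. Recall that a knotted torus in $\sphere^3$ bounds a solid torus whose core is a non-trivial knot.

\begin{cor}
\label{cor:tori}
Let $M_t$, $t \in [0,T)$, be a smooth flow of tori in the unit $\sphere^3$ around a knot of genus $\gamma \geq 1$. Then every non-zero class $\alpha$ in the knot exterior satisfies
\begin{equation}
\label{eq:seifert}
\area_t(\alpha) \geq \frac{2\pi}{3}(2\gamma-1)(e^{3t}-1).
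\end{equation}
Moreover, for a universal constant $C$,
\[
T \leq 1 + \frac13\log\Big(1 + \frac{C\operatorname{Area}(M_0)}{2\gamma-1}\Big).
\]
\end{cor}

\begin{proof}
Inequality \eqref{eq:seifert} is Theorem \ref{thm:area} with $\kappa=6$.

Let $a = \operatorname{Area}(M_0)$ and suppose that $1 \leq t_1 < T$. Area decreases at the rate $\int H^2$, so there is a $t \in [t_1-1,t_1]$ with $\int_{M_t}H^2 \leq a$. Then $\int_{M_t}|H| \leq a$. Topping \cite{Top08} proved that the intrinsic diameter of a closed connected surface in Euclidean space is at most a universal constant times the integral of the length of its mean curvature vector. In $\RR^4$ that length is at most $|H|+2$, so $M_t$ has diameter at most $Ca$.

The group $\pi_1(M_t)$ is generated by loops of length at most three times the diameter. One of them is non-zero in the homology of the solid torus $U$ bounded by $M_t$. Push it slightly into $U$ and call it $\ell$. The geodesic cone over $\ell$ from a point $p$ has area at most $\int_\ell \tan(d(p,\cdot)/2)$. Averaging over $p \in \sphere^3$, we find a cone of area at most $Ca$. Its part outside $U$ is a relative cycle in the knot exterior $X$, whose class corresponds to $[\ell] \neq 0$ under
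\[
H_2(X,\partial X) \cong H_2(\sphere^3,U) \cong H_1(U).
\]
So \eqref{eq:seifert} gives $(2\gamma-1)(e^{3(t_1-1)}-1) \leq Ca$, and we let $t_1 \to T$.
\end{proof}

\section{The Thurston Norm of Finite Covers}
\label{sec:covers}

We now determine what the conclusion of Corollary \ref{cor:vanishing} means topologically. To show that the norm is non-zero, it is enough to find a loop which is non-trivial in rational homology but has zero intersection number with every sphere, disc, annulus and torus.

\begin{lemma}
\label{lem:essential}
Let $Y$ be a finite cover of a piece with non-empty boundary. Let $P$ be a connected surface in $Y$ with $\chi(P) \geq 0$ and $[P] \neq 0$. Then $P$ is an annulus or a torus, and its inclusion is essential.
\end{lemma}

\begin{proof}
Since $[P] \neq 0$, the inclusion is not homotopic into $\partial Y$.

Suppose that $P$ is a sphere, a disc, or an annulus that is not $\pi_1$-injective. As $\pi_1(Y)$ is torsion free, each boundary curve of $P$ is null-homotopic in $Y$, and therefore in $\partial Y$. Capping these curves with singular discs in $\partial Y$ gives a singular sphere representing $[P]$. Since $\pi_2(Y)=0$, we get $[P]=0$, a contradiction.

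Suppose that $P$ is a torus that is not $\pi_1$-injective. The image of $\pi_1(P)$ is torsion free, so it is trivial or infinite cyclic. As $Y$ is aspherical, the inclusion factors up to homotopy through a circle, and again $[P]=0$.
\end{proof}

\begin{lemma}
\label{lem:loop}
Let $Y$ be a piece with non-empty boundary that is not an $I$-bundle over a closed surface. Then there are a finite cover $Y'$ and a loop $c$ in $Y'$ such that:
\begin{enumerate}
\item $c$ is non-zero in $H_1(Y';\QQ)$;
\item $c \cdot P = 0$ for every connected surface $P$ in $Y'$ with $\chi(P) \geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be as in Theorem \ref{thm:jsj}.

\emph{The case $W=Y$.} By hypothesis $Y$ must be Seifert fibred. If its base orbifold had non-negative Euler characteristic, $Y$ would be a solid torus or an $I$-bundle over the torus or the Klein bottle. The first has compressible boundary and the others are excluded. So the base has negative Euler characteristic, and it is finitely covered by an orientable surface $E$ with boundary and $\chi(E)<0$. The corresponding cover of $Y$ is an oriented circle bundle over $E$, and hence is a product $Y' = E \times \sphere^1$.

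Let $c$ be a fibre, so that (1) holds. Up to sign, $c\cdot P$ is the degree of the projection $(P,\partial P) \to (E,\partial E)$. If this degree is non-zero, the image of $\pi_1(P)$ has finite index in the non-abelian free group $\pi_1(E)$. That is impossible when $\chi(P) \geq 0$, since $\pi_1(P)$ is then abelian.

\emph{The case $W \neq Y$.} There is a loop $c_0$ in the interior of $Y$, disjoint from $W$, that has infinite order in $\pi_1(Y)$. If $W$ is empty, take any non-trivial loop. Otherwise, take a non-trivial curve on a frontier component of $W$ and push it to the side away from $W$.

Let $G_i$ be as in Theorem \ref{thm:rfrs}. Some power $c_0^m \neq 1$ lies in $G_0$, and there is a last index $i$ with $c_0^m \in G_i$. Since $c_0^m \notin G_{i+1}$, it is non-zero in $H_1(G_i;\QQ)$. Let $Y'$ be the cover corresponding to $G_i$, and let $c$ be the lift of $c_0^m$. Then (1) holds.

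Suppose that $P$ is connected, with $\chi(P) \geq 0$ and $c \cdot P \neq 0$. By Lemma \ref{lem:essential}, $P$ is an essential annulus or torus in $Y'$. Its projection to $Y$ is also essential, because a homotopy into $\partial Y$ would lift. By Theorem \ref{thm:jsj}, the projection is homotopic into $W$ as a map of pairs. The lifted homotopy moves $P$ into the preimage of $W$, which is disjoint from $c$. Thus $c \cdot P = 0$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:covers}
Suppose that the Thurston norm vanishes identically on every finite cover of $X$. Then every piece of $X$ is either closed or an $I$-bundle over a closed surface.
\end{prop}

\begin{proof}
Suppose that a piece $Y$ is neither, and take $Y'$ and $c$ from Lemma \ref{lem:loop}. Let $Y_0 \subset X$ be the component of the cut manifold from which $Y$ is obtained by adding balls. Let $Y_0' \subset Y'$ be its preimage. We may assume that $c$ lies in the interior of $Y_0'$.

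Since $\pi_1(Y)$ is a free factor of $\pi_1(X)$, there is a retraction $r : \pi_1(X) \to \pi_1(Y)$. Let $X'$ be the finite cover corresponding to $r^{-1}(\pi_1(Y'))$, and let $\cuts'$ be the preimage of $\cuts$. This subgroup meets $\pi_1(Y)$ in $\pi_1(Y')$, so $Y_0'$ is one of the components of $X'$ cut along $\cuts'$. The map $H_1(X';\QQ) \to H_1(Y';\QQ)$ induced by $r$ takes $[c]$ to $[c]$. Hence $c$ is non-zero in $H_1(X';\QQ)$, and by duality there is an $\alpha \in H_2(X',\partial X')$ with $c \cdot \alpha \neq 0$.

By hypothesis $x(\alpha)=0$. So $\alpha$ is represented by a surface $P$ all of whose components have $\chi \geq 0$. Make $P$ transverse to $\cuts'$. As $\cuts'$ consists of spheres and discs, we can remove the intersections one at a time. First we do surgery on $P$ along circles that are innermost in $\cuts'$, and then along arcs that are outermost. These surgeries preserve the class $\alpha$. They turn a sphere, disc, annulus or torus into a union of surfaces of these same types. We may therefore assume that $P$ is disjoint from $\cuts'$.

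Now only components contained in $Y_0'$ can meet $c$. Take such a component and cap off any boundary curves it has on the boundary spheres of $Y_0'$. This gives a connected surface in $Y'$ with $\chi \geq 0$ and the same intersection number with $c$. By Lemma \ref{lem:loop} that number is zero. Hence $c \cdot \alpha = 0$, a contradiction.
\end{proof}

\section{Ancient solutions are unknotted}
\label{sec:unknotted}

Corollary \ref{cor:vanishing} and Proposition \ref{prop:covers} together prove the following theorem, in which the solution need not be connected.

\begin{theorem}[Complementary regions]
\label{thm:regions}
Let $N$ be a closed oriented three-manifold with $R \geq 0$, and let $M_t$ be a closed embedded ancient solution in $N$. Let $X$ be a component of $N$ cut open along $M_t$. Then every piece of $X$ is either closed or an $I$-bundle over a closed surface.
\end{theorem}

The $I$-bundles do occur. In $\sphere^3 \subset \mathbb{C}^2$, the two tori $|z_1|^2-|z_2|^2 = \pm e^{4t}$, $t<0$, form an ancient solution and bound a product region. For a connected surface in $\sphere^3$, however, they are ruled out by topology.

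\begin{lemma}[Knotting is detected in a finite cover]
\label{lem:handlebody}
Let $\Omega \subset \sphere^3$ be a compact region with smooth connected boundary. If $\Omega$ is not a handlebody, then some finite cover of $\Omega$ contains a surface $S$ with $x([S]) \geq 1$.
\end{lemma}

\begin{proof}
Suppose that the norm vanishes on all finite covers. The complement of $\Omega$ is connected, so $\Omega$ is irreducible by Alexander's theorem. We may therefore take $\cuts$ to consist of discs.

Remove thin neighbourhoods of these discs from $\Omega$, and let $Y$ be a component of what remains. Then $\sphere^3 \setminus Y$ is connected, because each removed neighbourhood and each other component is adjacent to the connected set $\sphere^3 \setminus \Omega$. Every closed surface in $\sphere^3$ separates, so $\partial Y$ is connected.

If $\partial Y$ is not a sphere, then $Y$ is a piece with non-empty boundary. By Proposition \ref{prop:covers} it is an $I$-bundle over a closed surface. As $\partial Y$ is connected, the zero section is a closed one-sided surface in $\sphere^3$, which is impossible. So $\partial Y$ is a sphere and $Y$ is a ball. Thus $\Omega$ is cut into balls by discs, and it is a handlebody.
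\end{proof}

\begin{theorem}[Knotted surfaces have bounded age]
\label{thm:lifespan}
Let $N$ be Euclidean $\RR^3$, or $\sphere^3$ with a metric of non-negative scalar curvature. Let $M \subset N$ be a closed, connected, knotted surface. Then there are a number $T_M<\infty$ and a $C^1$-neighbourhood $\mathcal{U}$ of $M$ with the following property. If $M_t$, $t \in [-T,0]$, is a smooth embedded solution of \eqref{eq:mcf} with $M_0 \in \mathcal{U}$, then $T \leq T_M$.
\end{theorem}

\begin{proof}
One side $\Omega$ of $M$, in $\sphere^3$ or in $\RR^3 \cup \{\infty\}$, is not a handlebody. By Lemma \ref{lem:handlebody} there are a finite cover $\Omega'$ and a surface $S$ in $\Omega'$ with $x([S]) \geq 1$. If $\infty \in \Omega$, we move $S$ off the finitely many points above $\infty$. Then $S$ has finite area $a$ in the metric pulled back from $N$.

Let $\mathcal{U}$ consist of the surfaces $\varphi(M)$, where $\varphi$ is a compactly supported diffeomorphism of $N$ with Lipschitz constant at most $2$. This is a $C^1$-neighbourhood of $M$. Suppose that $M_0 = \varphi(M)$, and transport $\Omega$, $\Omega'$ and $S$ by $\varphi$. Then $S$ has area at most $4a$ at time $0$.

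If $\infty \notin \Omega$, then by section \ref{sec:regions} the flow makes $\Omega'$ into a supersolution on $[-T,0]$. Theorem \ref{thm:area} gives
\begin{equation}
\label{eq:age}
2\pi T \leq 2\pi T\, x([S]) \leq 4a.
\end{equation}

If $\infty \in \Omega$, choose an open round ball in $\RR^3$ containing the projection of $S$ and every $M_t$, $t \in [-T,0]$. Let $X$ be the part of $\Omega'$ lying over the closure of this ball. It is obtained from $\Omega'$ by removing finitely many open balls, so $[S]$ still has norm at least $1$ in $X$, by section \ref{sec:norm}. By section \ref{sec:regions}, $X$ is a supersolution on $[-T,0]$. The ball depends on the flow but $a$ does not, and we obtain \eqref{eq:age} again.

In both cases we may take $T_M = 2a/\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A time slice of an ancient solution is the final slice of flows of arbitrarily long duration. By Theorem \ref{thm:lifespan} it is unknotted.

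Conversely, the round $\sphere^3$ contains closed embedded minimal surfaces of every genus \cite{Law70a}. These are stationary ancient solutions, and so they are unknotted. By \cite{Wal68}, every unknotted surface is isotopic to one of them.
\end{proof}

\begin{remark}
The proof uses that the flow is closed, to find least area surfaces. It also uses that the flow is smooth at all earlier times, to carry the topology of the complement backwards. We make no claim about non-compact solutions or about weak solutions that pass through singularities.
\end{remark}

\begin{thebibliography}{ZOKA22}
\footnotesize

\bibitem[Ago08]{Ago08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem[Ago13]{Ago13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[Amb15]{Amb15} L. Ambrozio, \emph{Rigidity of area-minimizing free boundary surfaces in mean convex three-manifolds}, J. Geom. Anal. 25 (2015).

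\bibitem[AFW15]{AFW15} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[BaL25]{BaL25} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BLM21]{BLM21} T. Bourni, M. Langford and A. Mramor, \emph{On the construction of closed nonconvex nonsoliton ancient mean curvature flows}, Int. Math. Res. Not. (2021).

\bibitem[BS23]{BS23} H. Bray and D. Stern, \emph{Scalar curvature and harmonic one-forms on three-manifolds with boundary}, Comm. Anal. Geom. 31 (2023).

\bibitem[BIS16]{BIS16} P. Bryan, M. Ivaki and J. Scheuer, \emph{On the classification of ancient solutions to curvature flows on the sphere}, arXiv:1604.01694.

\bibitem[BL16]{BL16} P. Bryan and J. Louie, \emph{Classification of convex ancient solutions to curve shortening flow on the sphere}, J. Geom. Anal. 26 (2016).

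\bibitem[Cha22]{Cha22} J. Charyyev, \emph{A compact non-convex ancient curve shortening flow}, arXiv:2204.05978.

\bibitem[CM22]{CM22} K. Choi and C. Mantoulidis, \emph{Ancient gradient flows of elliptic functionals and Morse index}, Amer. J. Math. 144 (2022).

\bibitem[CSSZ26]{CSSZ26} K. Choi, D.-H. Seo, W.-B. Su and K.-W. Zhao, \emph{Classification of ancient finite-entropy curve shortening flows}, arXiv:2603.09112.

\bibitem[CoM05]{CoM05} T. Colding and W. Minicozzi, \emph{Estimates for the extinction time for the Ricci flow on certain 3-manifolds and a question of Perelman}, J. Amer. Math. Soc. 18 (2005).

\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[FF60]{FF60} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).

\bibitem[Gr\"u87]{Gru87} M. Gr\"uter, \emph{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. 58 (1987).

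\bibitem[Ham99]{Ham99} R. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999).

\bibitem[Hem76]{Hem76} J. Hempel, \emph{3-manifolds}, Ann. of Math. Studies 86, 1976.

\bibitem[HS15]{HS15} G. Huisken and C. Sinestrari, \emph{Convex ancient solutions of the mean curvature flow}, J. Differential Geom. 101 (2015).

\bibitem[JS79]{JS79} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no. 220.

\bibitem[Joh79]{Joh79} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[KM97]{KM97} P. Kronheimer and T. Mrowka, \emph{Scalar curvature and the Thurston norm}, Math. Res. Lett. 4 (1997).

\bibitem[Law70a]{Law70a} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem[Law70b]{Law70b} H. B. Lawson, \emph{The unknottedness of minimal embeddings}, Invent. Math. 11 (1970).

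\bibitem[Liu13]{Liu13} Y. Liu, \emph{Virtual cubulation of nonpositively curved graph manifolds}, J. Topol. 6 (2013).

\bibitem[MSY82]{MSY82} W. Meeks, L. Simon and S.-T. Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982).

\bibitem[Mra20]{Mra20} A. Mramor, \emph{An unknottedness result for noncompact self shrinkers}, arXiv:2005.01688.

\bibitem[MW20]{MW20} A. Mramor and S. Wang, \emph{On the topological rigidity of compact self-shrinkers in $\RR^3$}, Int. Math. Res. Not. (2020).

\bibitem[Per03]{Per03} G. Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

\bibitem[PW14]{PW14} P. Przytycki and D. Wise, \emph{Graph manifolds with boundary are virtually special}, J. Topol. 7 (2014).

\bibitem[PW18]{PW18} P. Przytycki and D. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).

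\bibitem[SY79]{SY79} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).

\bibitem[Thu86]{Thu86} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339.

\bibitem[Top08]{Top08} P. Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. 83 (2008).

\bibitem[Wal68]{Wal68} F. Waldhausen, \emph{Heegaard-Zerlegungen der 3-Sph\"are}, Topology 7 (1968).

\bibitem[Wis21]{Wis21} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, 2021.

\bibitem[ZOKA22]{ZOKA22} Y. Zhang, C. Olson, I. Khan and S. Angenent, \emph{Nonconvex ancient solutions to curve shortening flow}, arXiv:2204.05253.

\end{thebibliography}

\end{document}
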